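\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\hh}{\hat{h}_f}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{mainth}{Theorem}
\newtheorem{maincoro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
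\newtheorem{remark}{Remark}[section]
\newtheorem{fact}{Fact}[section]

\begin{document}

\title[Logarithmic equidistribution over function fields]{Logarithmic equidistribution, Diophantine approximation and Ih's conjecture in dynamics over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f$ be a rational function of degree $d>1$ over the function field of a curve in characteristic $0$. We show that the Galois orbits of preperiodic points of $f$, and of iterated preimages of a point, are equidistributed at every place even against test functions having a logarithmic pole at an algebraic point. No condition is put on $f$ or on the pole, which may lie in the Julia set. This proves the function field case of the conjectures of Ih and of Sookdeo on integral points. It also proves both conjectures over finitely generated rings, unless the map and the base point are defined over $\overline{\bQ}$. As an application, an algebraic family of rational functions which is neither isotrivial nor a Latt\`es family has only finitely many cycles of constant multiplier.
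\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be an algebraically closed field with a complete non-trivial absolute value, archimedean or not. We write $[\cdot,\cdot]$ for the chordal metric on $\bP^1=\bP^1(K)$, and $\sP^1$ for the Berkovich projective line. A rational function $f$ of degree $d>1$ determines an equilibrium measure $\mu_f$ on $\sP^1$ and a kernel
\begin{gather*}
 \Phi_f(z,w)=\log[z,w]-g_f(z)-g_f(w),
\end{gather*}
where $g_f$ is continuous. The kernel is normalized so that the potential $U_\nu:=\int\Phi_f(\cdot,w)\rd\nu(w)$ of a measure $\nu$ vanishes identically for $\nu=\mu_f$.

If probability measures $\nu_i$ tend weakly to $\mu_f$, then $\limsup_iU_{\nu_i}(\alpha)\le0$ for every $\alpha\in\bP^1$. We speak of {\itshape logarithmic equidistribution at} $\alpha$ when $U_{\nu_i}(\alpha)\to0$. This is a Diophantine property, since one atom very close to $\alpha$ can destroy it. The averaged pullback $(f^n)^*(a)/d^n$ of a point $a$ has potential $\Phi_f(f^n(\alpha),a)/d^n$ at $\alpha$, and for these measures the property is known. Recall that a point is {\itshape wandering} if its orbit is infinite, and {\itshape preperiodic} otherwise.

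\begin{theorem}[Silverman \cite{Sil}, Szpiro and Tucker \cite{ST}]\label{th:ST}
Let $f$, $a$ and $\alpha$ be defined over a number field, with $a$ non-exceptional and $\alpha$ wandering. Then $\Phi_f(f^n(\alpha),a)/d^n\to0$ at every place.
\end{theorem}

Szpiro and Tucker also treat the set of all points of period $n$, and function fields. Okuyama \cite{Ok} applied this estimate at the wandering critical points. He deduced that pullbacks are asymptotically Fekete, and obtained a local proof of the quantitative equidistribution of Favre and Rivera-Letelier \cite{FR}.

These results concern a whole pullback or a whole set of periodic points. Such a set may split into many small Galois orbits. The individual orbits are still equidistributed \cite{BR,FR}, but Theorem \ref{th:ST} does not control how close they come to $\alpha$. We study this question.

\begin{definition}
Let $k$ be a number field or the function field of a curve, $f\in k(z)$ of degree $d>1$, and $a,\alpha\in\bP^1(k)$. Put
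\begin{gather*}
 \cP=\cP(f,a):=\{x\in\bP^1(\overline{k});\ x\text{ is preperiodic}\}\cup\bigcup_{n\ge0}f^{-n}(a).
\end{gather*}
For $x\in\bP^1(\overline{k})$, let $\nu_x$ be the uniform probability measure on the Galois orbit of $x$ over $k$. For each place $v$ we embed $\overline{k}$ in the completed algebraic closure $\bC_v$ of $k_v$, and we mark by the suffix $v$ the objects formed over $K=\bC_v$.

Let $S$ be a finite set of places, including the archimedean ones. We say that $x$ is {\itshape $S$-integral relative to} $\alpha$ if $[y,\alpha]_v=1$ for every conjugate $y$ of $x$ and every $v\notin S$.
\end{definition}

Suppose that $k$ is a number field and that $\alpha$ is wandering. Ih conjectured that only finitely many preperiodic points are $S$-integral relative to $\alpha$ \cite{BIR}. Sookdeo conjectured the same for the iterated preimages of $a$ \cite{So}. By the product formula, both would follow from logarithmic equidistribution of the $\nu_x$ at $\alpha$. Smallness of the height of $x$ alone does not give this \cite{Au}.

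Ih's conjecture is known for power, Chebyshev and Latt\`es maps, through linear forms in logarithms \cite{BIR,IT}. For general $f$, Petsche \cite{Pe} proved it when $\alpha$ lies in the Fatou set at every place. Sookdeo's conjecture holds when the number of Galois orbits in $f^{-n}(a)$ stays bounded \cite{So,JL}. Over function fields, the Latt\`es case is covered by bounds for tangencies on elliptic surfaces \cite{CDMZ,UU}. The Fatou hypothesis is not known to be automatic there either (cf.\ \cite{DM}). See \cite{survey} for further background.

From now on, $k=k_0(B)$ is the function field of a smooth projective curve $B$ over an algebraically closed field $k_0$ of characteristic $0$. Our principal result is

\begin{mainth}\label{th:log}
Let $f\in k(z)$ have degree $d>1$, and let $a,\alpha\in\bP^1(k)$. Then for every place $v$ of $k$ and every $\epsilon>0$, all but finitely many $x\in\cP(f,a)$ satisfy
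\begin{gather*}
 \left|\int\Phi_{f,v}(\alpha,y)\,\rd\nu_x(y)\right|<\epsilon.
\end{gather*}
\end{mainth}

It settles the function field case of both conjectures. Let $\hh$ be the canonical height over $k$.

\begin{mainth}\label{th:Ih}
Suppose that $\hh(\alpha)>0$, which is the case if $f$ is not isotrivial and $\alpha$ is wandering. Then for every finite set $S$ of places of $k$, only finitely many $x\in\cP(f,a)$ are $S$-integral relative to $\alpha$.
\end{mainth}

Both conjectures make sense over any finitely generated subring of $\bC$. The next theorem leaves only the maps and base points defined over number fields.

\begin{mainth}\label{th:fg}
Let $R\subset\bC$ be a finitely generated ring, and let $f$, $a$ and $\alpha$ be defined over its field of fractions, with $\deg f>1$. Suppose that $\alpha$ is wandering and that the pair $(f,\alpha)$ is not conjugate to a pair defined over $\overline{\bQ}$. Then only finitely many $x\in\cP(f,a)$ have Zariski closure in $\bP^1_R$ disjoint from that of $\alpha$.
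\end{mainth}

Liouville's inequality bounds $\log(1/[x,\alpha]_v)$ on $\cP\setminus\{\alpha\}$ by a constant times the degree of $x$. The constant can be taken arbitrarily small.

\begin{maincoro}\label{th:Roth}
In the setting of Theorem $\ref{th:log}$, for every $v$ and $\epsilon>0$ there is $C>0$ such that every $x\in\cP(f,a)\setminus\{\alpha\}$ satisfies
\begin{gather*}
 \log\frac{1}{[x,\alpha]_v}\le\epsilon\,[k(x):k]+C.
\end{gather*}
\end{maincoro}

As in \cite{Ok}, the critical points are the most interesting choice of $\alpha$. Let $f^\#$ be the chordal derivative and $L_v(f):=\int\log f^\#\rd\mu_{f,v}$ the Lyapunov exponent at $v$. For a periodic point $x$, let $p(x)$ be its period and $\lambda(x)\in\overline{k}$ its multiplier.

\begin{maincoro}\label{th:multiplier}
Let $f\in k(z)$ have degree $d>1$.
\begin{enumerate}
\item For every place $v$, as $x$ runs through distinct periodic points,
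\begin{gather*}
 \frac{1}{p(x)}\int\log|\lambda(y)|_v\,\rd\nu_x(y)\to L_v(f).
\end{gather*}
\item If $f$ is neither isotrivial nor a flexible Latt\`es map, then only finitely many cycles of $f$ have their multiplier in $k_0$.
\end{enumerate}
\end{maincoro}

Assertion (1) was known for the average over all cycles of a given period \cite{ST,Ok2}. Assertion (2) strengthens McMullen's theorem \cite{Mc} that such an $f$ has at least one non-constant multiplier.

\begin{remark}
The proofs need a parameter that varies, so the conjectures over number fields remain open. We obtain no rate in Theorem \ref{th:log}, and we do not treat positive characteristic.
\end{remark}

The proof of Theorem \ref{th:log} is complex analytic. We regard $f$ as a family $(f_t)$ over $B$, and $\alpha$ as a marked point with bifurcation measure $\mu_\alpha$. A failure of the theorem produces an open set $\Omega$ of parameters over which curves coming from $\cP$ follow $\alpha$ extremely closely. The iterates of these curves have small area, which forces $\mu_\alpha(\Omega)=0$. On the other hand, a definite part of $\mu_\alpha$ must be the Laplacian of a non-negative function supported in $\overline\Omega$. Magnifying this function, we get a local potential of some $\mu_{f_t}$ which vanishes on the Julia set and on all attracting and parabolic basins. No such potential exists.

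\begin{remark}
Several tools are borrowed. Lemma \ref{th:energy} is the regularization argument of \cite{FR}. Lemma \ref{th:embedding} combines Baker's inequality with Moriwaki's product formula \cite{Mo}, as Gauthier and Vigny do in \cite{GV2}. Limits of potentials on a parameter curve are used in \cite{DF}, and the passage from parameter space to phase space is central in \cite{JX}. Lemma \ref{th:Lopes} is a local variant of Lopes's characterization of polynomials \cite{Lo}.
\end{remark}

Section \ref{sec:facts} collects background. In Section \ref{sec:proof} we deduce the theorems and corollaries from a convergence statement, Proposition \ref{th:key}, which is proved in Section \ref{sec:key}.

\section{Background}\label{sec:facts}

Our references are \cite{BR} and \cite[\S2]{Ok} for potential theory on $\sP^1$, and \cite{Mi} for complex dynamics.

Let $\|\cdot\|$ be the maximum norm on $K^2$ if $K$ is non-archimedean, and the Euclidean norm otherwise. A homogeneous lift $F:K^2\to K^2$ of $f$ is {\itshape normalized} if $\Res F=1$. Its escape rate $G:=\lim_jd^{-j}\log\|F^j\|$ satisfies $G\circ F=d\cdot G$. For normalized $F$ and any lifts $p,q\in K^2\setminus\{0\}$ of $z,w\in\bP^1$,
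\begin{gather}
 \Phi_f(z,w)=\log|p\wedge q|-G(p)-G(q).\label{eq:kernel}
\end{gather}
In particular $\Phi_f$ is invariant under conjugation by $\mathit{SL}(2,K)$. If $K$ is non-archimedean and $F$ also has integral coefficients, then $G=\log\|\cdot\|$.

For a finite set $Z\subset\bP^1$, let $\nu_Z$ be the uniform probability measure on $Z$, and put
\begin{gather*}
 U_Z:=U_{\nu_Z},\qquad\cE(Z):=\sum_{x,y\in Z,\ x\neq y}\Phi_f(x,y).
\end{gather*}

\begin{fact}[{\cite[Theorem 1.1]{Ba06}}]\label{th:Baker}
There is $C=C(f,K)$ such that $\cE(Z)\le CD\log D$ whenever $D:=\#Z\ge2$.
\end{fact}

Over $\bC$ we need a uniform and more precise statement.

\begin{lemma}\label{th:energy}
Let $F$ range over a compact set of normalized lifts over $\bC$. There is $C>0$ such that for every $Z\subset\bP^1(\bC)$ with $D:=\#Z\ge2$ and every $z\in\bP^1(\bC)$,
\begin{enumerate}
\item $\cE(Z)\le CD\log D$;
\item if $\cE(Z)\ge-D^{5/4}$, then $U_Z(z)\le CD^{-1/4}$;
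\item if $\cE(Z)\ge-D^{5/4}$ and $[z,Z]\ge\exp(-D^{1/4})$, then $|U_Z(z)|\le CD^{-1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near the unit sphere the functions $G$ are uniformly bounded and uniformly $\kappa$-H\"older continuous, for some $\kappa\in(0,1]$. Fix $\eta\in(0,1/4]$. For $z\in\bP^1$, choose a unit lift $p$ and a unit vector $p^\perp$ with $p\wedge p^\perp=1$. Let $\lambda_z$ be the image in $\bP^1$ of the normalized length on the circle $\{p+\zeta p^\perp;|\zeta|=\eta\}$.

Put $I(\lambda,\lambda'):=\int\Phi_f\,\rd(\lambda\times\lambda')$. By \eqref{eq:kernel} and the submean inequality,
\begin{gather*}
 I(\lambda_z,\lambda_w)\ge\Phi_f(z,w)-C\eta^\kappa,\qquad I(\lambda_z,\lambda_z)\ge\log\eta-C.
\end{gather*}
If $[z,w]\ge4\eta$, the mean value property gives $|I(\lambda_z,\lambda_w)-\Phi_f(z,w)|\le C\eta^\kappa$.

The form $-I$ is positive semidefinite on measures with continuous potential, because this is so in total mass $0$ and $U_{\mu_f}\equiv0$. Hence $\lambda:=D^{-1}\sum_{x\in Z}\lambda_x$ satisfies
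\begin{gather*}
 0\le-D^2I(\lambda,\lambda)\le-\cE(Z)+D\log(1/\eta)+CD+CD^2\eta^\kappa.
\end{gather*}
The choice $\eta=D^{-1/\kappa}/4$ gives (1).

For (2) and (3), take $\eta=\exp(-D^{1/4})/4$. Then $-I(\lambda,\lambda)\le CD^{-3/4}$ and $-I(\lambda_z,\lambda_z)\le CD^{1/4}$. By the Cauchy--Schwarz inequality, $|I(\lambda,\lambda_z)|\le CD^{-1/4}$. It remains to compare $I(\lambda,\lambda_z)$ with $U_Z(z)$.
\end{proof}

We turn to $k=k_0(B)$. Its places are the points $v\in B(k_0)$, with $|\cdot|_v=e^{-\ord_v}$. Let $h$ be the Weil height on $\bP^1(\overline{k})$. A finite Galois stable set $Y\subset\bP^1(\overline{k})$ defines a curve over $B$ together with a map to $\bP^1$, whose total degree is $\sum_{y\in Y}h(y)$.

\begin{fact}[{\cite[\S10]{BR}, \cite{Ba09}}]\label{th:height}
The difference $h-\hh$ is bounded, and $\hh\circ f=d\cdot\hh$. So $h$ is bounded on $\cP$. If $F$ is a normalized lift over $k$ and $p\in k^2$ lifts $\alpha$, then $\hh(\alpha)=\sum_vG_v(p)$. For $x\neq\alpha$, the product formula gives
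\begin{gather}
 \sum_vU_{\nu_x,v}(\alpha)=-\hh(\alpha)-\hh(x).\label{eq:product}
\end{gather}
If $Z_i$ are finite Galois stable sets with $\#Z_i\to\infty$ and $\max_{Z_i}\hh\to0$, then $\nu_{Z_i}\to\mu_{f,v}$ weakly at every $v$. If $f$ is not isotrivial, then $\hh$ vanishes only at preperiodic points.
\end{fact}

\begin{fact}[{Moriwaki's Northcott theorem \cite[\S4]{Mo}}]\label{th:Northcott}
If $f$ and $a$ are defined over a finitely generated extension $L$ of $\bQ$, then $\cP(f,a)$ has only finitely many points of any given degree over $L$.
\end{fact}

Suppose now that $k_0=\bC$. Let $\Lambda=B\setminus S$, with $S$ finite and non-empty, be such that a normalized lift $F$ of $f$ has regular coefficients on $\Lambda$. We obtain a holomorphic family $(f_t)_{t\in\Lambda}$. Its escape rate $G_t(p)$ is continuous and plurisubharmonic on $\Lambda\times(\bC^2\setminus\{0\})$. We normalize the Laplacian by $\Delta\log|t|=\delta_0$, and let $\omega$ be the Fubini--Study form of mass $1$. For the marked point $\alpha=0$, put
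\begin{gather*}
 p_0:=(0,1),\qquad\Gamma(t):=G_t(p_0),\qquad\mu_\alpha:=\Delta\Gamma,\qquad\alpha_j(t):=f_t^j(0).
\end{gather*}

\begin{fact}[{\cite[\S3]{De}, \cite{GV1}}]\label{th:mass}
The measure $\mu_\alpha$ has no atom, $d^{-j}\alpha_j^*\omega\to\mu_\alpha$ weakly on $\Lambda$, and $\mu_\alpha(\Lambda)=\hh(\alpha)$.
\end{fact}

\begin{fact}[\cite{Ho}]\label{th:compact}
On a connected Riemann surface, let $(\varphi_i)$ be subharmonic functions which are locally uniformly bounded above. Then a subsequence converges to a function $\varphi$, either locally uniformly to $\varphi\equiv-\infty$, or in $L^1_{\mathrm{loc}}$ with $\varphi$ subharmonic. For compact $V$ and continuous $\chi$,
\begin{gather*}
 \limsup_i\,\sup_V(\varphi_i-\chi)\le\sup_V(\varphi-\chi)
\end{gather*}
along this subsequence (Hartogs's lemma). If $(\varphi_i)$ is bounded below at some point, then for every closed coordinate disk $V$ there is $c>0$ such that the area integrals $\int_Ve^{-c\varphi_i}$ are bounded.
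\end{fact}

\begin{fact}[{Ahlfors, see \cite[Chapter 5]{Ha}}]\label{th:Ahlfors}
Let $B_1,\dots,B_5\subset\bP^1(\bC)$ be open disks with disjoint closures. There is $C>0$ with the following property. Let $\varphi$ be meromorphic near a closed disk $V$, and let $\ell$ be the spherical length of $\varphi|\partial V$. Then $V$ contains at least $\int_V\varphi^*\omega-C\ell$ {\itshape simple islands}, that is, disjoint domains each mapped conformally by $\varphi$ onto one of the $B_m$.
\end{fact}

By a {\itshape basin} of a complex rational function we mean the set of Fatou points whose orbits converge to a given attracting, superattracting or parabolic cycle.

\begin{lemma}\label{th:persist}
For all but countably many $t_0\in\Lambda$, the following holds. If $z_0$ lies in a basin of $f_{t_0}$, then $z$ lies in a basin of $f_t$ for every $(t,z)$ near $(t_0,z_0)$.
\end{lemma}

\begin{proof}
For each $q$, the number of distinct fixed points of $f_t^q$ is constant outside a finite subset of $\Lambda$. Take $t_0$ outside all these subsets. Only parabolic basins need an argument.

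Choose $q$ such that $f_{t_0}^{qj}(z_0)$ tends to a fixed point of $f^q_{t_0}$ of multiplier $1$, and let $m+1$ be its multiplicity. This fixed point does not split, so it moves holomorphically with constant multiplicity. In a coordinate depending holomorphically on $t$, we have $f_t^q(\zeta)=\zeta+\zeta^{m+1}+O(\zeta^{m+2})$. In terms of $w=-1/(m\zeta^m)$ this reads $w\mapsto w+1+o(1)$ as $w\to\infty$, uniformly in $t$. So a fixed half-plane $\{\Re w>R\}$ defines attracting petals for all $t$ near $t_0$, and the orbit of $z_0$ enters one of them.
\end{proof}

\section{Proof of Theorems \ref{th:log}, \ref{th:Ih} and \ref{th:fg}}\label{sec:proof}

A Galois orbit over $k$ is a union of Galois orbits over any finite extension of $k$. So in proving Theorem \ref{th:log} and Corollary \ref{th:Roth} we may replace $k$ by a finite extension. We may also conjugate by $\mathit{SL}(2,k)$. We thus assume that $\alpha=0$ and that $f$ has a normalized lift $F$ over $k$.

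Let $\tilde a$ be the lift $(a,1)$ of $a$, or $(1,0)$ if $a=\infty$. Fix a place $v$. Choose a finite set $S\ni v$ such that $F$ and $\tilde a$ have regular coefficients on $\Lambda:=B\setminus S$. Choose a finitely generated field $L_0\subset k_0$ over which $B$, each point of $S$, $F$ and $\tilde a$ are defined, and put $L:=L_0(B)$.

Let $(x_i)$ be a sequence of distinct points in $\cP\setminus\{0\}$. It suffices to show that $U_{\nu_{x_i},v}(0)\to0$ along a subsequence. Let $Z_i$ be the Galois orbit of $x_i$ over the smaller field $L$. By Fact \ref{th:Northcott}, $D_i:=\#Z_i\to\infty$, and we assume $D_i\ge2$. Put $n_i:=\infty$ if $x_i$ is preperiodic, and otherwise define $n_i$ by $f^{n_i}(x_i)=a$. Then $D_i\le d^{n_i}$, so $n_i\to\infty$ and $\hh(x_i)\to0$.

\begin{lemma}\label{th:conjugate}
The functions $\Phi_{f,v}(0,\cdot)$ and $[0,\cdot]_v$ have the same distribution under $\nu_{Z_i}$ as under $\nu_{x_i}$.
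\end{lemma}

\begin{proof}
Put $H:=\Gal(\overline{L}/\overline{L_0}(B))$, a normal subgroup of $\Gal(\overline{L}/L)$. Since $\overline{L_0}$ is algebraically closed, the $H$-orbit $Y$ of $x_i$ is its Galois orbit over $k$. The set $Z_i$ is a disjoint union of sets $\tau(Y)$ with $\tau\in\Gal(\overline{L}/L)$. As $v$ is $L_0$-rational, $|\tau(\cdot)|_v$ and $|\cdot|_v$ agree on $\overline{L_0}(B)$. Hence $|\tau(\cdot)|_v=|\tau'(\cdot)|_v$ on $\overline{L}$ for some $\tau'\in H$. So the two functions have the same distribution on $\tau(Y)$ as on $\tau'(Y)=Y$.
\end{proof}

For $x\in Z_i$, choose a lift $\tilde x\in\overline{L}{}^2$ which has a finite orbit under $F$ if $n_i=\infty$, and which satisfies $F^{n_i}(\tilde x)=\tilde a$ otherwise. By homogeneity, such a lift exists and is unique up to a root of unity. Put
\begin{gather*}
 Q_i:=\prod_{x\in Z_i}p_0\wedge\tilde x,\qquad\fD_i:=\prod_{x,y\in Z_i,\ x\neq y}\tilde x\wedge\tilde y.
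\end{gather*}
Both are Galois invariant up to roots of unity, so $Q_i^{e_i},\fD_i^{e_i}\in L\setminus\{0\}$ for some $e_i\ge1$. Hence $|Q_i|$ and $|\fD_i|$ make sense for every absolute value of $L$.

Embed $\overline{L}$ in any field $K$ as in Section \ref{sec:intro}. Then $G(\tilde x)=d^{-n_i}G(\tilde a)$ for $x\in Z_i$, where $d^{-\infty}=0$. By \eqref{eq:kernel},
\begin{align}
 U_{Z_i}(0)&=D_i^{-1}\log|Q_i|-G(p_0)-d^{-n_i}G(\tilde a),\label{eq:U}\\
 \bigl|\cE(Z_i)-\log|\fD_i|\bigr|&\le2D_i|G(\tilde a)|.\label{eq:E}
\end{align}
If $K$ is non-archimedean and $F$ and $\tilde a$ are integral, then
\begin{gather}
 \|\tilde x\|=1\quad(x\in Z_i),\qquad|Q_i|\le1,\qquad|\fD_i|\le1.\label{eq:integral}
\end{gather}
In particular $Q_i^{e_i}$ and $\fD_i^{e_i}$ are regular on $\Lambda$.

The reason for working over $L$ is that it provides an archimedean place at which $\fD_i$ is not too small.

\begin{lemma}\label{th:embedding}
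After passing to a subsequence, there is an embedding $\sigma:L\to\bC$ such that $\log|\fD_i|_\sigma\ge-D_i^{9/8}$ for every $i$.
\end{lemma}

\begin{proof}
Choose a transcendence basis $T=(T_1,\dots,T_m)$ of $L/\bQ$ and a non-zero $q\in\bZ[T]$ such that the coefficients of $F$ and $\tilde a$ are integral over $\bZ[T,1/q]$. After a translation and a dilation of $T$ over $\bQ$, and a corresponding change of $q$, we may assume that $q$ has no zero on the unit torus $\mathbb{T}\subset\bC^m$. Let $N_i\in\bQ(T)$ be the norm of $\fD_i^{e_i}$.

Let $\pi$ be a prime element of $\bZ[T]$. If $\pi\nmid q$, then $\ord_\pi N_i\ge0$ by \eqref{eq:integral}. If $\pi\mid q$, apply Fact \ref{th:Baker} and \eqref{eq:E} at the finitely many places of $L$ above $\pi$. This gives $\ord_\pi N_i\ge-Ce_iD_i\log D_i$. Hence $q^{J_i}N_i\in\bZ[T]$ for some $0\le J_i\le Ce_iD_i\log D_i$. A non-zero integer polynomial has non-negative logarithmic Mahler measure. So, with respect to the Haar measure,
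\begin{gather}
 \int_{\mathbb{T}}\log|N_i|\ge-Ce_iD_i\log D_i.\label{eq:Mahler}
\end{gather}

Almost every $\theta\in\mathbb{T}$ defines an embedding of $\bQ(T)$ in $\bC$. Under its extensions $\sigma$ to $L$, the coefficients of $F$ and $\tilde a$ are bounded independently of $\theta$. By Lemma \ref{th:energy}(1) and \eqref{eq:E}, there is $C_0$ such that every term of
\begin{gather*}
 X_i(\theta):=\sum_{\sigma\text{ above }\theta}\bigl(C_0D_i\log D_i-\log|\fD_i|_\sigma\bigr)
\end{gather*}
is non-negative. By \eqref{eq:Mahler}, $\int_{\mathbb{T}}X_i\le CD_i\log D_i$.

Pass to a subsequence with $\sum_iD_i^{-1/8}\log D_i<\infty$. Then $\sum_iD_i^{-9/8}X_i(\theta)$ converges for almost every $\theta$. Any $\sigma$ above such a $\theta$ has the required property for all large $i$.
\end{proof}

We now replace $k_0$ by $\bC$, extending the constants of $L$ through $\sigma|L_0$. This changes neither $\hh(0)$ nor the right-hand side of \eqref{eq:U} at the places in $S$. The embedding $\sigma$ becomes evaluation at a point $t_*\in\Lambda(\bC)$. The functions
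\begin{gather*}
 u_i(t):=D_i^{-1}\log|Q_i(t)|
\end{gather*}
are subharmonic on $\Lambda$, and $\log|\fD_i(t_*)|\ge-D_i^{9/8}$.

\begin{proposition}\label{th:key}
If $\hh(0)>0$, then $u_i\to\Gamma$ in $L^1_{\mathrm{loc}}(\Lambda)$.
\end{proposition}

\begin{proof}[Proof of Theorem $\ref{th:log}$]
The measure $e_iD_i\Delta u_i$ is the divisor of $Q_i^{e_i}$ on $\Lambda$. A principal divisor on $B$ has degree $0$, so
\begin{gather*}
 \sum_{s\in S}D_i^{-1}\log|Q_i|_s=(\Delta u_i)(\Lambda).
\end{gather*}
The lower limit of the right-hand side is at least $\hh(0)$. This is trivial if $\hh(0)=0$, and otherwise follows from Proposition \ref{th:key} and Fact \ref{th:mass}. Since $\hh(0)=\sum_{s\in S}G_s(p_0)$, \eqref{eq:U} yields
\begin{gather*}
 \liminf_i\sum_{s\in S}U_{Z_i,s}(0)\ge0.
\end{gather*}

On the other hand, $\nu_{Z_i}\to\mu_{f,s}$ by Fact \ref{th:height}, and $\Phi_{f,s}(0,\cdot)$ is upper semicontinuous. So $\limsup_iU_{Z_i,s}(0)\le0$ for each $s\in S$. Therefore $U_{Z_i,v}(0)\to0$, and Lemma \ref{th:conjugate} gives $U_{\nu_{x_i},v}(0)\to0$.
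\end{proof}

\begin{proof}[Proof of Corollary $\ref{th:Roth}$]
Suppose that it fails. Then there is a sequence of distinct $x_i\in\cP\setminus\{0\}$ with $\log(1/[x_i,0]_v)\ge\epsilon[k(x_i):k]+i$. We use the notation above.

Put $\chi:=\max\{0,\log(r/[0,\cdot]_v)\}$, extended to $\sP^1$, with $r>0$ so small that $\int\chi\,\rd\mu_{f,v}<\epsilon$. The function $\Phi_{f,v}(0,\cdot)+\chi$ extends continuously to $\sP^1$. Since $\nu_{Z_i}\to\mu_{f,v}$ and $U_{Z_i,v}(0)\to0$, we get $\int\chi\,\rd\nu_{Z_i}<\epsilon$ for large $i$. By Lemma \ref{th:conjugate}, $\chi(x_i)\le\epsilon[k(x_i):k]$. This is a contradiction for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:Ih}$]
Enlarge $S$ so that $f$ has good reduction outside $S$. Then $\Phi_{f,v}=\log[\cdot,\cdot]_v$ for $v\notin S$. If $x$ is $S$-integral relative to $\alpha$, then \eqref{eq:product} gives
\begin{gather*}
 \sum_{v\in S}U_{\nu_x,v}(\alpha)\le-\hh(\alpha)<0.
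\end{gather*}
By Theorem \ref{th:log}, this holds for only finitely many $x\in\cP$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:fg}$]
Let $L$ be the field of fractions of $R$. Conjugate $f$ by the M\"obius map sending $\alpha,f(\alpha),f^2(\alpha)$ to $0,1,\infty$, and write the result $f_1\in L(z)$ in lowest terms with monic denominator. By hypothesis, some coefficient $\tau_1$ of $f_1$ is transcendental. Extend it to a transcendence basis $\tau_1,\dots,\tau_m$ of $L$. Let $k_0\subset\bC$ be the algebraic closure of $\bQ(\tau_2,\dots,\tau_m)$. Then $k:=k_0L$ is the function field of a curve over $k_0$.

We claim that $\hh(\alpha)>0$ over $k$. Otherwise $f$ is isotrivial, by Fact \ref{th:height}. In a coordinate where $f$ is constant we have $\hh=h$, so $\alpha$ is constant too. Then $f_1\in k_0(z)$, which is absurd.

The ring $R$ is integral at all places of $k$ outside a finite set $S$. A point whose closure in $\bP^1_R$ avoids that of $\alpha$ is then $S$-integral relative to $\alpha$, and Theorem \ref{th:Ih} applies.
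\end{proof}

\begin{proof}[Proof of Corollary $\ref{th:multiplier}$]
After a finite extension, the critical points of $f$ are $k$-rational. We discard the finitely many cycles containing one of them.

(1) By \cite[\S3]{Ok}, there is a constant $b$ such that at the place $v$,
\begin{gather*}
 \log f^\#(z)-2g_f(f(z))+2g_f(z)=b+\sum_c\Phi_f(z,c),
\end{gather*}
the sum being over the critical points with multiplicity. Integration against $\mu_{f,v}$ shows that $b=L_v(f)$. Summing along the cycle of $x$ and averaging over conjugates, we get
\begin{gather*}
 \frac{1}{p(x)}\int\log|\lambda|_v\,\rd\nu_x=L_v(f)+\frac{1}{p(x)}\sum_{j=0}^{p(x)-1}\sum_cU_{\nu_{f^j(x)},v}(c).
\end{gather*}
Now apply Theorem \ref{th:log} with $\alpha=c$ for each $c$.

(2) By McMullen \cite[Theorem 2.2]{Mc}, some critical point $c$ is wandering. Let $S$ be the set of places of bad reduction. Suppose that a conjugate of a periodic point $x$ has the same reduction as $c$ at some $v\notin S$. Then its multiplier has absolute value $<1$ at $v$. So every periodic point with $\lambda(x)\in k_0\setminus\{0\}$ is $S$-integral relative to $c$, and Theorem \ref{th:Ih} applies.
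\end{proof}

\section{Proof of Proposition \ref{th:key}}\label{sec:key}

We keep the notation of Section \ref{sec:proof}, with $k_0=\bC$ and $\hh(0)>0$. Below, $V$ denotes a closed coordinate disk in $\Lambda$. Constants may depend on $V$, but not on $i$, $j$ or $t\in V$.

By \eqref{eq:integral}, each $\tilde x$ is regular and nowhere zero on the normalization of $\Lambda$ in a finite extension of $k$. Evaluating at a point above $t\in\Lambda$, we get a family $Z_{i,t}$ of $D_i$ points of $\bP^1(\bC)$. They are preperiodic for $f_t$ if $n_i=\infty$, and lie in $f_t^{-n_i}(a(t))$ otherwise. They are distinct when $\fD_i(t)\neq0$, and then \eqref{eq:U} and \eqref{eq:E} hold for $f_t$ and $Z_{i,t}$. The vectors $\tilde x(t)$ are locally uniformly bounded, so the $u_i$ are locally uniformly bounded above.

Put $\rho_i:=\exp(-D_i^{1/4})$.

\begin{lemma}\label{th:Cartan}
There are $c>0$ and sets $E_i\subset V$ of area $O(\exp(-cD_i^{1/8}))$ such that for large $i$ and every $t\in V\setminus E_i$,
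\begin{enumerate}
\item $u_i(t)\le\Gamma(t)+CD_i^{-1/4}$;
\item $|u_i(t)-\Gamma(t)|\le CD_i^{-1/4}$ if $[0,Z_{i,t}]\ge\rho_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\varphi_i:=D_i^{-9/8}\log|\fD_i|$ are subharmonic on $\Lambda$, and $\varphi_i(t_*)\ge-1$. By Lemma \ref{th:energy}(1) and \eqref{eq:E}, they are locally uniformly bounded above. By Fact \ref{th:compact}, the sets $E_i:=\{t\in V;\varphi_i(t)<-D_i^{1/8}/2\}$ have the required area.

For large $i$ and $t\in V\setminus E_i$, \eqref{eq:E} gives $\cE(Z_{i,t})\ge-D_i^{5/4}$. Now apply Lemma \ref{th:energy}(2),(3) with $z=0$, and use \eqref{eq:U}.
\end{proof}

Pass to a subsequence along which $u_i$ converges to $u$ as in Fact \ref{th:compact}, where $u\equiv-\infty$ is allowed. We have to show that $u=\Gamma$. By Lemma \ref{th:Cartan}(1), $u\le\Gamma$ almost everywhere, and hence everywhere. Put
\begin{gather*}
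 \delta:=\Gamma-u\ge0,\qquad\Omega:=\{t\in\Lambda;\delta(t)>0\}.
\end{gather*}
The set $\Omega$ is open. If $V\subset\Omega$, then $\limsup_i\sup_V(u_i-\Gamma)<0$ by Hartogs's lemma. So by Lemma \ref{th:Cartan}(2),
\begin{gather}
 [0,Z_{i,t}]<\rho_i\quad\text{for large }i\text{ and every }t\in V\setminus E_i.\label{eq:close}
\end{gather}
The next two lemmas are consequences of \eqref{eq:close}.

\begin{lemma}\label{th:area}
We have $\mu_\alpha(\Omega)=0$.
\end{lemma}

\begin{proof}
Fix $V\subset\Omega$, and put
\begin{gather*}
 j=j_i:=\min\{n_i,\lfloor(\log D_i)^2\rfloor\}.
\end{gather*}
Then $j\to\infty$ and $f^j(Z_i)\subset\cP$. Moreover $\#f^j(Z_i)=o(d^j)$, since this number is $1$ if $j=n_i$, and is at most $D_i$ in any case. We write $y^\#:=|y'|/(1+|y|^2)$ for a meromorphic function $y$ of $t$.

There is $M>1$ such that $(t,z)\mapsto f_t^j(z)$ is $M^j$-Lipschitz near $V\times\bP^1$ for every $j$. Fix $t\in V$, and compose this map with a rotation of the sphere sending $\alpha_j(t)$ to $0$. The result $\Psi$ is bounded by $1$ on the bidisk of radius $M^{-j}/4$ around $(t,0)$. By Cauchy's estimates, its derivatives of order $1$ and $2$ are $O(M^{2j})$ on the bidisk of half this radius. Note that $M^{4j}\le\exp(C(\log D_i)^2)$, so that $2\rho_i<M^{-j}/8$ for large $i$.

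Outside a finite set of parameters, the points of $Z_{i,t}$ are given by local holomorphic branches $x(t)$. For almost every $t\in V\setminus E_i$, \eqref{eq:close} provides a branch with $|x(t)|<2\rho_i$. Let $y(t):=f_t^j(x(t))$, a branch of $f^j(Z_i)$. Comparing $\partial_t\Psi(t,0)$ with the derivative of $\Psi(t,x(t))$, we obtain
\begin{gather}
 \alpha_j^\#(t)\le2y^\#(t)+CM^{2j}\bigl(\rho_i+|x'(t)|\bigr).\label{eq:compare}
\end{gather}

Since $h$ is bounded on $\cP$, the maps to $\bP^1$ defined by $Z_i$ and by $f^j(Z_i)$ have total degrees $O(D_i)$ and $O(\#f^j(Z_i))$, respectively. Summing over the branches of $Z_i$ and of $f^j(Z_i)$, we therefore have the area bounds
\begin{gather*}
 \int_V\sum_{x:\,|x(t)|<2\rho_i}|x'|^2\le C\rho_i^2D_i,\qquad\int_V\sum_y(y^\#)^2\le C\,\#f^j(Z_i).
\end{gather*}
Square \eqref{eq:compare} and integrate over $V\setminus E_i$. On $E_i$, use $\alpha_j^\#\le CM^j$. This gives
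\begin{gather*}
 \int_V\alpha_j^*\omega\le C\,\#f^j(Z_i)+CM^{4j}\bigl(\rho_i^2D_i+\exp(-cD_i^{1/8})\bigr)=o(d^j).
\end{gather*}
By Fact \ref{th:mass}, $\mu_\alpha$ vanishes on the interior of $V$.
\end{proof}

\begin{lemma}\label{th:basin}
For almost every $t\in\Omega$, the point $0$ lies in no basin of $f_t$.
\end{lemma}

\begin{proof}
Since $\hh(0)>0$, the point $0$ is preperiodic for only countably many $f_t$. Almost every $t\in V\subset\Omega$ lies outside $E_i$ for infinitely many $i$. Take such a $t$ for which $0$ is not preperiodic, and suppose that $0$ lies in the basin of a cycle $\mathcal{C}$.

The preperiodic points in this basin are the iterated preimages of $\mathcal{C}$ if $\mathcal{C}$ is attracting or superattracting, and there are none if $\mathcal{C}$ is parabolic. So $0$ has a neighborhood $N$ which contains no preperiodic point and on which $f_t^n$ tends uniformly to $\mathcal{C}$. For large $n$ we have $N\cap f_t^{-n}(a(t))=\emptyset$: use the first property of $N$ if $a(t)\in\mathcal{C}$, and the second otherwise. Hence $N\cap Z_{i,t}=\emptyset$ for large $i$, contradicting \eqref{eq:close}.
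\end{proof}

By Fact \ref{th:mass}, $\mu_\alpha\neq0$. By Lemma \ref{th:area}, $\delta=0$ on $\supp\mu_\alpha$. In particular $u\not\equiv-\infty$, and $\Delta\delta=\mu_\alpha-\Delta u$. We now transfer $\delta$ to the dynamical plane.

\begin{lemma}\label{th:magnify}
Suppose that $\Omega\neq\emptyset$. Then there are $t_0\in\Lambda$, an open disk $B_0\subset\bP^1(\bC)$ meeting the Julia set $\cJ(f_{t_0})$, and a continuous function $w$ on $B_0$ such that $\Delta w=\mu_{f_{t_0}}$, and $w$ vanishes on $\cJ(f_{t_0})$ and on every basin of $f_{t_0}$.
\end{lemma}

\begin{proof}
{\itshape The parameter.} If $\Delta u\ge\mu_\alpha$, then $\delta$ is superharmonic, non-negative and has a zero, so $\delta\equiv0$. Hence the density of $\Delta u$ with respect to $\mu_\alpha$ is $<1$ on a set of positive $\mu_\alpha$-measure. By the differentiation theorem for Radon measures, there are $t_0\in\supp\mu_\alpha$ and $c\in(0,1]$ such that the signed measure $\xi:=\Delta\delta-c\mu_\alpha$ satisfies
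\begin{gather}
 |\xi|(V_r)=o(\mu_\alpha(V_r))\quad(r\to0).\label{eq:density}
\end{gather}
Here $V_r$ is the open disk of radius $r$ around $t_0$ in a fixed coordinate. Since $\mu_\alpha$ has no atom, we may choose $t_0$ satisfying the conclusion of Lemma \ref{th:persist}.

{\itshape The islands.} Choose five disks with disjoint closures, centered at points of $\cJ(f_{t_0})$. Fix a small $r$, and take $r'<r$ with $\mu_\alpha(V_{r'})>\frac23\mu_\alpha(V_r)$. By Fact \ref{th:mass}, $\int_{V_r}\alpha_j^*\omega=O(d^j)$, and for large $j$,
\begin{gather*}
 \int_{V_{r'}}\alpha_j^*\omega\ge\tfrac23d^j\mu_\alpha(V_r).
\end{gather*}
By the Cauchy--Schwarz inequality, $\alpha_j$ has length $O(d^{j/2})$ on some circle of radius between $r'$ and $r$ around $t_0$. By Fact \ref{th:Ahlfors}, $V_r$ contains at least $\frac12d^j\mu_\alpha(V_r)$ simple islands of $\alpha_j$ for large $j$. One of them has $|\xi|$-measure at most $2d^{-j}|\xi|(V_r)/\mu_\alpha(V_r)$.

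Let $r\to0$ and use \eqref{eq:density}. We obtain one of the five disks, say $B_0$, integers $j_m$, and univalent maps $\psi_m:B_0\to\Lambda$ such that
\begin{gather*}
 \alpha_{j_m}\circ\psi_m=\mathrm{id},\qquad\psi_m\to t_0\ \text{uniformly},\qquad d^{j_m}|\xi|(\psi_m(B_0))\to0.
\end{gather*}

{\itshape The limit.} Let $z\mapsto s(z)\in\bC^2\setminus\{0\}$ be a holomorphic lift of the identity near $\overline{B_0}$, and put
\begin{gather*}
 w_m:=d^{j_m}\delta\circ\psi_m\ge0,\qquad\Gamma_m(z):=G_{\psi_m(z)}(s(z)).
\end{gather*}
Then $\Gamma_m$ tends uniformly to $\Gamma_\infty:=G_{t_0}\circ s$, and $\Delta\Gamma_\infty=\mu_{f_{t_0}}$. The vector $F_{\psi_m(z)}^{j_m}(p_0)$ is a nowhere vanishing holomorphic multiple of $s(z)$. So $d^{j_m}\Gamma\circ\psi_m-\Gamma_m$ is harmonic. It follows that:
\begin{itemize}
\item $\Gamma_m-w_m$ is subharmonic and uniformly bounded above;
\item $\Delta w_m-c\Delta\Gamma_m\to0$ in total variation;
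\item $w_m=0$ on $\supp\Delta\Gamma_m=\psi_m^{-1}(\supp\mu_\alpha)$.
\end{itemize}

Let $z\in\cJ(f_{t_0})\cap B_0$. Since $\Delta\Gamma_m\to\mu_{f_{t_0}}$, there are $z_m\to z$ with $w_m(z_m)=0$. In particular $\Gamma_m-w_m$ does not tend to $-\infty$ locally uniformly. So a subsequence of $(w_m)$ converges in $L^1_{\mathrm{loc}}(B_0)$ to some $w_\infty\ge0$ with $\Delta w_\infty=c\mu_{f_{t_0}}$. We take its continuous representative, which differs from $c\Gamma_\infty$ by a harmonic function.

Write $A_\eta\varphi(z)$ for the mean of a function $\varphi$ over the disk of radius $\eta$ around $z$. The submean inequality for $\Gamma_m-w_m$ at $z_m$ reads
\begin{gather*}
 A_\eta w_m(z_m)\le A_\eta\Gamma_m(z_m)-\Gamma_m(z_m).
\end{gather*}
Let $m\to\infty$ and then $\eta\to0$. We get $w_\infty(z)=0$. Thus $w_\infty$ vanishes on $\cJ(f_{t_0})\cap B_0$.

Finally, let $z_0\in B_0$ lie in a basin of $f_{t_0}$. By Lemma \ref{th:persist}, $z_0$ has a neighborhood $N$ such that for large $m$, every $z\in N$ lies in a basin of $f_t$, where $t=\psi_m(z)$. As $z=f_t^{j_m}(0)$, so does the point $0$. By Lemma \ref{th:basin}, $w_m=0$ almost everywhere on $N$. Hence $w_\infty=0$ on $N$, and $w:=w_\infty/c$ is as required.
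\end{proof}

The following lemma excludes the conclusion of Lemma \ref{th:magnify}.

\begin{lemma}\label{th:Lopes}
Let $g\in\bC(z)$ have degree $d>1$, and let $B_0$ be an open disk meeting $\cJ:=\cJ(g)$. There is no continuous function $w$ on $B_0$ which satisfies $\Delta w=\mu_g$ and vanishes on $\cJ$ and on every basin of $g$.
\end{lemma}

\begin{proof}
Suppose that $w$ exists. It does not vanish identically near any point of $\cJ\cap B_0$, since $\supp\mu_g=\cJ$. By Sullivan's theorem and the classification of periodic components, every Fatou component either lies in a basin or is eventually mapped onto a rotation domain, that is, a Siegel disk or a Herman ring. So $g$ has a rotation domain. We will use the fact that for every open set $N$ meeting $\cJ$, we have $g^n(N)\supset\cJ$ for large $n$.

{\itshape Uniqueness.} We claim that a harmonic function $H$ on a disk meeting $\cJ$, which vanishes on $\cJ$, is identically zero. Suppose not. Near each of its zeros, $H$ has the form $\Re\zeta^m$ in a holomorphic coordinate. So some point of $\cJ$ has a neighborhood $N$ such that $N\setminus\{H=0\}$ is dense in $N$ and has finitely many components. Then $N$ meets only finitely many Fatou components.

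For large $n$, the open set $g^n(N)$ contains $\cJ$, and so it meets every Fatou component. Hence there are finitely many of them, and $g$ permutes them. Each is therefore completely invariant under an iterate of $g$. This is impossible for a rotation domain, on which the first return map is injective. The claim follows.

{\itshape Extension along $\cJ$.} Given $y\in\cJ$, choose $z\in\cJ\cap B_0$ and $n$ with $g^n(z)=y$. Let $e$ be the local degree of $g^n$ at $z$. Push the germ of $w$ at $z$ forward by $g^n$, and multiply by $d^n/e$. Since $(g^n)^*\mu_g=d^n\mu_g$, we get a continuous potential of $\mu_g$ near $y$ which vanishes on $\cJ$.

By the claim, such a germ is unique at each point of $\cJ$. So these germs glue to a function $\hat w$ on a neighborhood of $\cJ$, and $\hat w=w$ near $\cJ\cap B_0$. The function $d^{-1}\hat w\circ g$ has the same two properties. Hence for each $n$,
\begin{gather}
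 \hat w\circ g^n=d^n\hat w\quad\text{on some neighborhood of }\cJ.\label{eq:functional}
\end{gather}

{\itshape Conclusion.} Let $W$ be a rotation domain of period $p$. Outside a compact subset, $W$ is a union of $g^p$-invariant circles on which \eqref{eq:functional} holds with $n=p$. On each of these circles, $\max|\hat w|=d^p\max|\hat w|$. So $\hat w=0$ in $W$ near $\partial W$. By \eqref{eq:functional}, the same is true in every Fatou component which is eventually mapped onto $W$.

Take a disk $N\subset B_0$ centered on $\cJ$ on which $w=\hat w$, and let $N'$ be a component of $N\setminus\cJ$. If $N'$ lies in a basin, then $w=0$ on $N'$. Otherwise, $w$ is harmonic on $N'$ and vanishes on the part of $N'$ close to a point of $\partial N'\cap N\subset\cJ$. So again $w=0$ on $N'$. Thus $w\equiv0$ on $N$, which is a contradiction.
\end{proof}

By Lemmas \ref{th:magnify} and \ref{th:Lopes}, $\Omega=\emptyset$. Hence every limit $u$ of $(u_i)$ equals $\Gamma$, and Proposition \ref{th:key} follows.\qed

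\end{document}
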